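\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\Lam}{\Lambda}
\newcommand{\Wl}{W_{\mathrm{lead}}}
\newcommand{\CO}{\operatorname{CO}}

\begin{document}

\title{Floer-nontrivial tori in rational and ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every rational or ruled symplectic four-manifold contains a Lagrangian torus with non-vanishing Floer cohomology. No condition is placed on the symplectic form: the manifold may have no almost toric fibration and no anticanonical divisor, and its volume may be arbitrarily small compared to the disks bounding the torus. The tori are built at transitions of the minimal model program and carried back to the initial manifold by a symplectic sum. As an application we obtain split-generators for the Fukaya categories of many rational surfaces with $c_1\cdot[\om]<0$, including the blowup of the projective plane along any packing by ten or more equal balls.
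\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Venugopalan and Woodward \cite{vw:split} proved, by degenerating the ambient manifold, that a torus orbit in a toric piece of a multiple cut is weakly unobstructed. Their main examples are toric fibers and fibers of almost toric four-manifolds. Such a torus is a non-zero object of the Fukaya category only if its potential has a critical point. One would like to know which manifolds contain such objects, and whether there are enough of them to generate. Charest--Woodward \cite{cw} proposed that they arise from the transitions of the minimal model program.

For rational surfaces, Floer-nontrivial tori are known in the toric case (Fukaya--Oh--Ohta--Ono \cite{fooo:toric}), in the monotone case (Vianna \cite{vianna}, Pascaleff--Tonkonog \cite{pt}; see also \cite{vw:at}), and for small blowups (Smith \cite{smith}, Charest--Woodward \cite{cw}, Venugopalan--Woodward--Xu \cite{vwx}, Hong--Kim \cite{hk}). These constructions use either a small parameter or a symplectic anticanonical divisor, and the latter forces $c_1\cdot[\om]>0$. A blowup of the plane along ten or more balls that nearly fill the volume has neither. In this paper we remove both restrictions. We call a compact symplectic four-manifold \emph{rational or ruled} if it is obtained from $\P^2$ or from an $S^2$-bundle over an oriented surface by a finite number of blowups.

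\begin{theorem}\label{thm:main}
Every rational or ruled symplectic four-manifold $(X,\om)$ contains an embedded Lagrangian torus $L$ with a weakly bounding cochain $b$ such that $HF(L,b)\cong H(L,\Lam)$. In particular, $L$ is not Hamiltonian displaceable.
\end{theorem}

\noindent Here $\Lam$ is the Novikov field over $\C$. No bulk deformation is used, and $[\om]$ need not be rational.

The torus in Theorem \ref{thm:main} belongs to the last transition of the minimal model program. To describe the others, suppose that $X$ is rational, and move the symplectic class along $[\om]-tc_1$, contracting exceptional spheres as their areas reach zero. This produces manifolds $X_t$ and classes $w_t\in H^2(X_t)$, up to a time $\tau$ at which $v(t):=w_t^2$ vanishes. The \emph{transition times} are $\tau$ and the areas $\eps_j$ of the contracted spheres; see Section \ref{subsec:mmp}. The function $v$ is twice the volume, and it increases at first if $c_1\cdot[\om]<0$.

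\begin{theorem}\label{thm:trans}
{\rm(Tori at transitions)} Let $X$ be rational and let $t$ be a transition time with
\begin{equation}\label{eq:cond}
[\om]^2>\min\{v(t),\,3t^2\}.
\end{equation}
Then $X$ contains a Lagrangian torus $L$ with a weakly bounding cochain $b$ such that $HF(L,b)\cong H(L,\Lam)$ and the potential $W(b)$ has valuation $t$.
\end{theorem}

Condition \eqref{eq:cond} always holds for $t=\tau$, and it holds for every transition if $c_1\cdot[\om]\ge0$. We say that the program has a \emph{generic ending} if no exceptional sphere shrinks exactly at time $\tau$, and the last surface is not the monotone $\P^1\times\P^1$. A transition is \emph{simple} if exactly one sphere is contracted.

\begin{corollary}\label{cor:gen}
{\rm(Split-generation)} Let $X$ be rational with a generic ending, and suppose that every simple transition satisfies \eqref{eq:cond}. Then the Fukaya category of $X$ is split-generated by Lagrangian tori and spheres, and its Hochschild cohomology is isomorphic to the quantum cohomology of $X$.
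\end{corollary}

\begin{example}
Let $X$ be the blowup of $\P^2$, with lines of area one, along $k$ balls of capacities less than $1/3$. Corollary \ref{cor:gen} applies in each of the following cases.
\begin{enumerate}
\item The balls fill at most two thirds of the volume.
\item Each capacity occurs at least twice. This includes every packing by $k\ge10$ equal balls, up to the volume bound $1/\sqrt k$.
\item There are ten balls, with capacities sufficiently close to a number $\eps<6/19$. Here $c_1\cdot[\om]<0$ as soon as $\eps>3/10$.
\end{enumerate}
\end{example}

We do not know whether a simple transition violating \eqref{eq:cond} is carried by a Lagrangian, so generation for all rational surfaces is not proved here. Corollary \ref{cor:gen} uses the generation criterion in the preprint of Abouzaid--Fukaya--Oh--Ohta--Ono \cite{afooo}. The two theorems do not.

The proofs present $X$ as a symplectic sum of a late stage of the program, which contains the torus, and a blown-up ruled surface over a curve of positive genus. The idea of placing balls in a disk bundle over such a curve is due to Biran \cite{biran}, who used it to prove packing stability. We combine it with a deformation argument showing that the sum does not change the low order terms of the potential.

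Section \ref{sec:back} collects the known results that we use. The invariance of low order terms is proved in Section \ref{sec:rel}, and the sum is constructed in Section \ref{sec:sum}. Theorems \ref{thm:main} and \ref{thm:trans} are proved in Section \ref{sec:tori}, and Corollary \ref{cor:gen} in Section \ref{sec:gen}.

\section{Background}\label{sec:back}

We identify homology and cohomology by Poincar\'e duality. The ball of capacity $\eps$ is $\{\pi|z|^2\le\eps\}\subset\C^2$, and blowing it up creates a sphere of area $\eps$.

\subsection{Symplectic classes and surfaces}

Let $(X,\om)$ be rational or ruled. An \emph{exceptional class} is the class of an embedded symplectic sphere of square $-1$. Exceptional classes pair non-negatively with each other, when distinct, and with the fiber class of a ruling. Let $\K(X)$ be the set of real classes $a$ such that $a^2>0$, $a\cdot[\om]>0$, and $a$ is positive on exceptional classes. By Li--Liu \cite{ll}, it is the set of classes of symplectic forms deformation equivalent to $\om$. In particular it is open.

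\begin{definition}
{\rm(Configuration)} A \emph{configuration} is a finite collection $C=(C_i)$ of closed connected embedded symplectic surfaces, meeting transversally and without triple points, together with a tamed almost complex structure near the double points for which the $C_i$ are holomorphic. We require every sphere in $C$ to have square at least $-1$.
\end{definition}

\begin{theorem}\label{thm:known}
Let $(X,\om)$ be rational or ruled, and let $C$ be a configuration.
\begin{enumerate}
\item\label{k:unique} {\rm(Uniqueness; \cite{mcd98,ll})} Any symplectic form on $X$ in the class $[\om]$ is diffeomorphic to $\om$.
\item\label{k:exist} {\rm(Surfaces; \cite[Lemma 2.6]{dlw})} If $A\in\K(X)$ is integral and positive on each $C_i$, then every large multiple of $A$ is the class of a surface that can be added to $C$.
\item\label{k:stab} {\rm(Stability; \cite[Theorem 1.3]{dlw}, extending \cite{dl})} If $a\in\K(X)$ is positive on each $C_i$, then any form in the class $a$ that is deformation equivalent to $\om$ admits a configuration smoothly isotopic to $C$.
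\item\label{k:sphere} {\rm(Lagrangian spheres; \cite{lw}, \cite[Corollary 1.5]{dlw})} If $E,E'$ are orthogonal exceptional classes of equal area, then $E-E'$ is the class of a Lagrangian sphere.
\end{enumerate}
\end{theorem}

\subsection{The minimal model program}\label{subsec:mmp}

\begin{lemma}\label{lem:normal}
{\rm(Normal form)} A rational or ruled $(X,\om)$ is a blowup of a manifold $Y$, with exceptional classes $E_1,\dots,E_k$ of areas $0<\eps_j\le\tau$, where either $Y=\P^2$ and the line class $H$ has area $3\tau$, or $Y$ is an $S^2$-bundle and the fiber class $F$ has area $2\tau$. If $X$ is rational, we may arrange that
\begin{equation}\label{eq:normal}
[\om]=\tau c_1+cF+\sum_j(\tau-\eps_j)E_j,\qquad c\ge0,
\end{equation}
where $c=0$ if $Y=\P^2$.
\end{lemma}

\begin{proof}
Over a base of positive genus, replace $E_j$ by $F-E_j$ whenever this lowers the area. In the rational case, $[\om]+\sum\eps_jE_j-\tau c_1(Y)$ is a class on $Y$ vanishing on $H$ or $F$. It therefore has the form $cF$, and only the inequalities need proof. For $S^2\times S^2$ take $F$ to be the smaller factor.

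Otherwise $[\om]$ has a reduced form $hH-\sum\eps_jE_j$, with $\eps_1\ge\eps_2\ge\cdots$ and $h\ge\eps_1+\eps_2+\eps_3$, missing terms being zero \cite{kk}. If $\eps_1\le h/3$, take $Y=\P^2$. If not, put $F=H-E_1$ and $2\tau=h-\eps_1$, so that $\eps_j\le\tau$ for $j\ge3$. If $\eps_2\le\tau$, contract $E_2,E_3,\dots$; evaluating on $E_1$ gives $c=(3\eps_1-h)/2>0$. If $\eps_2>\tau$, contract $F-E_2,E_3,\dots$; evaluating on $H-E_2$ gives $c=\eps_1-\eps_2\ge0$.
\end{proof}

Suppose that $X$ is rational, and fix a normal form. For $t\in[0,\tau]$ let $X_t$ be obtained by blowing down the $E_j$ with $\eps_j\le t$, and regard $H^2(X_t)$ as a subspace of $H^2(X)$. Define
\begin{equation}\label{eq:wt}
\begin{split}
w_t&:=[\om]-tc_1(X)-\sum_{\eps_j\le t}(t-\eps_j)E_j\\
&\phantom{:}=(\tau-t)c_1(X_t)+cF+\sum_{\eps_j>t}(\tau-\eps_j)E_j
\end{split}
\end{equation}
and $v(t):=w_t^2$. Thus $v(0)=[\om]^2$ and $v(\tau)=0$. The ending is generic if $\eps_j<\tau$ for all $j$, and either $Y=\P^2$ or $c>0$.

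\begin{lemma}\label{lem:vol}
Let $0<t<\tau$. Then $w_t\in\K(X_t)$. If $v(t)<v(0)$, then $c_1(X_t)\cdot w_t>0$. If $c_1\cdot[\om]\ge0$, then $v(t)<v(0)$.
\end{lemma}

\begin{proof}
The function
\[
\ell(t):=c_1(X_t)\cdot w_t=c_1\cdot[\om]-tc_1^2-\sum_j\max(t-\eps_j,0)
\]
is concave, with $\ell(\tau)=2c\ge0$ and $v'=-2\ell$. If $v(t)<v(0)$, then $\ell$ is positive somewhere in $(0,t)$, hence on all of $[t,\tau)$, and so $v(t)>v(\tau)=0$. Thus $v(t)>0$ whether or not $v(t)<v(0)$. By \eqref{eq:wt}, $w_t$ is positive on $H$ or $F$ and on the remaining $E_j$, and it is at least $\tau-t$ on every other exceptional class. So $w_t\in\K(X_t)$. Finally, if $\ell(0)\ge0$, then $\ell>0$ on $(0,\tau)$, because $\ell$ is concave and not identically zero.
\end{proof}

\subsection{Disk potentials in dimension four}

Write $q$ for the Novikov variable, $\Lam_0\subset\Lam$ for the valuation ring and $\Lam_{>0}$ for its maximal ideal. Let $L$ be an oriented Lagrangian torus with its translation-invariant spin structure, and let $\mu$ be the Maslov index. We call a tamed almost complex structure $J$ \emph{regular} if non-constant spheres have $c_1\ge1$, non-constant disks have $\mu\ge2$, and simple disks and spheres are cut out transversally. For such $J$, let $n_\beta\in\Z$ be the signed count of disks in a class $\beta$ of index two whose boundary passes through a generic point $p\in L$. For $b\in H^1(L,\Lam_0)$ put $y=\exp(b)$ and
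\[
W(y)=\sum_{\mu(\beta)=2}n_\beta\,q^{\om(\beta)}y^{\partial\beta}.
\]

\begin{theorem}\label{thm:fooo}
{\rm(Fukaya--Oh--Ohta--Ono \cite{fooo,fooo:toric}, \cite[Appendix]{fooo:s2})} For regular $J$, every $b\in H^1(L,\Lam_0)$ is a weakly bounding cochain with potential $W(y)$. If $y$ is a critical point of $W$, then $HF(L,b)\cong H(L,\Lam)$ and $L$ is non-displaceable.
\end{theorem}

We find critical points by Hensel's lemma: for a square system of convergent Laurent series over $\Lam_0$, a non-degenerate solution in $(\C^\times)^n$ of the reduction modulo $\Lam_{>0}$ lifts to a solution.

\section{Relatively monotone tori}\label{sec:rel}

Our tori are not monotone, and their potentials depend on choices. However, the failure of monotonicity is measured by intersections with a configuration. In this section we show that the terms with few such intersections are invariant.

\begin{definition}\label{def:rel}
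{\rm(Relative monotonicity)} Let $C$ be a configuration disjoint from $L$, and let $t>0$. The torus $L$ is \emph{$t$-monotone relative to $C$} if there are weights $a_i>0$ such that
\begin{equation}\label{eq:rel}
\om(\beta)=\tfrac t2\,\mu(\beta)+\sum_i a_i\,\beta\cdot C_i\qquad\text{for all }\beta\in\pi_2(X,L).
\end{equation}
A \emph{deformation} is a smooth path of symplectic forms for each of which $L$ is Lagrangian, $C$ is a configuration, and \eqref{eq:rel} holds, with $t$ and $a_i$ positive and varying continuously.
\end{definition}

A tamed almost complex structure is \emph{adapted} if it makes each $C_i$ holomorphic and agrees with the given structure near the double points. Adapted structures form a non-empty contractible space, and they can be chosen along any deformation with prescribed endpoints.

\begin{lemma}\label{lem:generic}
A generic adapted structure is regular. Fix $p\in L$. For a generic path of adapted structures along a deformation, non-constant spheres have $c_1\ge1$ and non-constant disks have $\mu\ge0$. Those with $c_1=1$ or $\mu=0$ do not pass through $p$.
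\end{lemma}

\begin{proof}
Spheres in $C$ have $c_1\ge1$ by adjunction and are disjoint from $L$. Every other simple sphere, and every simple disk, has injective points at which the structure may be perturbed freely. Their moduli spaces therefore have the expected dimensions $2c_1-2$ and $\mu-1$, increased by one for a path. Since $\mu$ is even, this gives the bounds for simple curves.

In a path, the spheres with $c_1=1$ and the simple disks with $\mu=0$ sweep out sets of dimension three and two in $X$, and the boundaries of these disks sweep out a set of dimension one in $L$. So they generically miss $p$. By Lazzarini's theorem \cite{lazz}, the class of any non-constant disk is a positive integral combination of classes of simple disks whose images cover its image. The statements for all disks follow.
\end{proof}

The \emph{degree} of $\beta$ is $\sum_i\beta\cdot C_i$. For a disk holomorphic for an adapted structure, each summand is non-negative. For generic adapted $J$ we define Laurent polynomials
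\[
\Wl=\sum_{\deg\beta=0}n_\beta\,y^{\partial\beta},\qquad
W_{C_i}=\sum_{\deg\beta=\beta\cdot C_i=1}n_\beta\,y^{\partial\beta}.
\]
By \eqref{eq:rel},
\begin{equation}\label{eq:expand}
W=q^t\Big(\Wl+\sum_iq^{a_i}W_{C_i}+\text{terms of degree at least two}\Big),
\end{equation}
and $q^{-t}W\equiv\Wl$ modulo $\Lam_{>0}$. The \emph{low order terms} of $L$ are the polynomial $\Wl$ and the restrictions of the $W_{C_i}$ to the critical locus of $\Wl$ in $(\C^\times)^2$.

\begin{proposition}\label{prop:inv}
{\rm(Deformation invariance)} The low order terms are independent of the generic adapted structure, and are constant in deformations.
\end{proposition}

\begin{proof}
Choose a generic path of adapted structures. Fix $\beta$ of index two and degree at most one, and consider the parametrized moduli space of disks in class $\beta$ with a boundary marking sent to $p$. By \eqref{eq:rel}, a non-constant disk of index zero has positive degree. So by Lazzarini's theorem a disk of index two and degree zero is simple. A disk of degree one meets $C$ once, transversally, and so has injective points near the intersection. The moduli space is therefore a one-manifold.

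Consider a stable map in its closure. If it had a non-constant sphere, that sphere would have $c_1=1$ and all the disk components would have index zero. This contradicts Lemma \ref{lem:generic}, since $p$ lies on a non-constant component. So the map consists of a disk of index two through $p$ and disks of index zero, each of positive degree. If $\deg\beta=0$ there are none of the latter, and the moduli space is compact. Hence $\Wl$ is invariant.

If $\deg\beta=\beta\cdot C_i=1$, a nodal limit consists of a disk through $p$ in a class $\beta'$ of degree zero, and one disk of index zero in a class $\alpha$ with $\alpha\cdot C_i=1$. The second disk has injective points near $C_i$, away from the first, so these nodal maps are cut out transversally. By the standard gluing and orientation formulas (\cite[Chapter 8]{fooo}; compare \cite[Proposition 3.9]{auroux}), each disk in class $\alpha$ changes $n_{\alpha+\beta'}$ by $\pm(\partial\alpha\cdot\partial\beta')n_{\beta'}$, with a sign independent of $\beta'$. It therefore changes $W_{C_i}$ by
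\[
\pm y^{\partial\alpha}\sum_{\deg\beta'=0}(\partial\alpha\cdot\partial\beta')\,n_{\beta'}\,y^{\partial\beta'}.
\]
The sum is a derivative of $\Wl$ along an invariant vector field, so it vanishes on the critical locus.
\end{proof}

\begin{remark}\label{rem:compute}
By Gromov compactness, the low order terms may be computed with any adapted structure for which the stable disks through $p$ of index two and degree at most one are smooth and cut out transversally. For $\Wl$ it is enough to consider the classes with $\beta\cdot C_i=0$ for all $i$.
\end{remark}

\begin{proposition}\label{prop:blow}
{\rm(Blowing up)} Let $L$ be $t$-monotone relative to $C$. Blow up disjoint balls of capacities $\eps_j<t$ in the complement of $L\cup C$. Then $L$ is $t$-monotone relative to $C\cup(E_j)$, and $\Wl$ and the restrictions of the $W_{C_i}$ to its critical locus are unchanged.
\end{proposition}

\begin{proof}
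Blowing up lowers $\om(\beta)$ by $\sum\eps_j\,\beta\cdot E_j$ and lowers $\mu(\beta)/2$ by $\sum\beta\cdot E_j$. So \eqref{eq:rel} holds with weight $t-\eps_j$ on $E_j$.

Shrinking the balls gives a deformation, so we may assume they are small. Take an adapted $J$ on the original manifold that is standard near the centers and otherwise generic. The disks of index two through $p$ miss the centers. The lift of $J$ to the blowup is adapted. A stable disk through $p$ of index two with $\beta\cdot E_j=0$ for all $j$ projects to a stable disk of index two, hence to one of these smooth disks. Being connected, it is the lift of that disk. Now apply Remark \ref{rem:compute}.
\end{proof}

The torus in the next result is the one studied, for small blowups, in \cite{smith,cw}.

\begin{proposition}\label{prop:exc}
{\rm(Exceptional torus)} Let $(Z,\om_Z)$ be a compact symplectic four-manifold containing $r\ge1$ disjoint balls, the first of capacity greater than $2t$ and the others of capacity $t$. Let $C$ be a configuration in their complement, and suppose that $[\om_Z]$ and $[\om_Z]-tc_1(Z)$ are combinations of the $[C_i]$ with positive coefficients. In the blowup of size $t$ at the $r$ centers, the torus
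\[
L_t=\{\pi|z_1|^2=\pi|z_2|^2=t\}
\]
in the first ball is $t$-monotone relative to $C$, with $\Wl=y_1+y_2+y_1y_2$.
\end{proposition}

\begin{proof}
For $0<s\le t$ let $\om_s$ be the blowup form of size $s$, chosen to be unchanged in the first ball outside capacity $3s/2$. Then
\[
[\om_s]=sc_1+([\om_Z]-sc_1(Z)),
\]
and the last class is a positive combination of the $[C_i]$ by convexity. This gives \eqref{eq:rel} on closed classes. It also holds on the two coordinate disks bounding $L_s$, which have area $s$, index two and degree zero. So $L_s$ is $s$-monotone relative to $C$. After an isotopy in the first ball that makes $L_s$ constant, we have a deformation. We may therefore take $s$ small.

Use an adapted structure that is standard on the balls. The stable disks contributing to $\Wl$ have area $s$, so by the monotonicity lemma they stay in the blowup of the first ball. Its spheres are covers of the exceptional curve. Its disks are proper transforms of pairs of Blaschke products. If these have degrees $d_1,d_2$ and $m$ common zeros, the index is $2(d_1+d_2-m)$. Index two therefore occurs only for smooth disks with $(d_1,d_2,m)=(1,0,0)$, $(0,1,0)$ or $(1,1,1)$. These are the three basic toric disks, which are regular and count with sign $+1$ \cite{co}.
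\end{proof}

\section{Sums with ruled surfaces}\label{sec:sum}

\subsection{The idea of the construction}

Consider a packing of $\P^2$, with lines of area one, by balls of capacity less than $1/3$. Cutting along a circle bundle over a smooth cubic splits $\P^2$ into a very small plane, which contains the Clifford torus, and a ruled surface over a torus with fibers of area almost $1/3$. In the ruled surface the only obstructions to packing are the volume and the area of the fiber, so all the balls fit there.

In general the initial manifold has no cubic along which to cut. We therefore start from the small piece and attach a ruled surface to it. The ruled surface needs one symplectic section, along which to glue, but not a second one disjoint from it. This allows $c_1\cdot[\om]$ to become negative even before any ball is blown up.

\begin{theorem}\label{thm:sum}
Let $(M,\om)$ be a compact symplectic four-manifold and $L\subset M$ a torus that is $\delta$-monotone relative to $C$. Let $\Sigma\subset M\setminus L$ be a closed connected symplectic surface of positive genus, meeting $C$ transversally and positively at smooth points, such that
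\begin{equation}\label{eq:link}
\beta\cdot\Sigma=\tfrac12\mu(\beta)\qquad\text{for all }\beta\in\pi_2(M,L).
\end{equation}
Let $f>0$ and $\eps_1,\dots,\eps_n\in(0,f)$, and suppose that the class
\[
a=[\om]+f[\Sigma]-\sum_j\eps_jE_j
\]
on the $n$-fold blowup of $M$ satisfies $a^2>[\om]^2$. Then $a$ is the class of a symplectic form for which $L$ is Lagrangian and $(\delta+f)$-monotone relative to $C\cup(E_j)$. The weights of $C$, the polynomial $\Wl$, and the restrictions of the $W_{C_i}$ to its critical locus are unchanged.
\end{theorem}

\subsection{Preliminaries on ruled surfaces}

Let $\Sigma$ be a symplectic surface with area form $\om_\Sigma$. Identify a neighborhood of $\Sigma$ with a disk bundle $\pi:N\to\Sigma$ in a Hermitian line bundle with unit circle bundle $P$. Let $\rho$ be the area of the disk of radius $|z|$. Let $\alpha$ be a connection form of period one with $d\alpha=-\nu\,\pi^*\om_\Sigma$ for a constant $\nu$. For a function $\phi$ put
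\[
\om_\phi=\pi^*\om_\Sigma+d(\phi(\rho)\alpha)=(1-\nu\phi)\,\pi^*\om_\Sigma+\phi'\,d\rho\wedge\alpha.
\]
This form is symplectic where $\phi'>0$ and $\nu\phi<1$. We call $\om_{\mathrm{id}}$ the \emph{standard form}. The following is a variant of a lemma of Gompf \cite{gompf}.

\begin{lemma}\label{lem:std}
Suppose that $\om$ is positive on the fibers of $\pi$ at the points of $\Sigma$. Then there is a one-form $\lambda$, supported in an arbitrarily small neighborhood of $\Sigma$, such that the forms $\om+s\,d\lambda$, $0\le s\le1$, are symplectic and positive on the fibers in that neighborhood, and $\om+d\lambda$ is standard near $\Sigma$.
\end{lemma}

\begin{proof}
At a point of $\Sigma$, split the tangent space into $T\Sigma$ and the fiber. In oriented bases $\om$ has diagonal coefficients $e,e'>0$ and an off-diagonal block $B$ with $\det B<ee'$. The standard form has diagonal coefficients $e,e''>0$ and no off-diagonal block. The Pfaffian of $(1-u)\om+u\om_{\mathrm{id}}$ is
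\[
(1-u)ee'+uee''-(1-u)^2\det B>0,\qquad 0\le u\le1.
\]
So all convex combinations are symplectic and positive on the fibers near $\Sigma$. Radial integration gives $\om_{\mathrm{id}}-\om=d\lambda'$ with $|\lambda'|=O(|z|)$. Take $\lambda=\chi\lambda'$, where $\chi$ is a logarithmic cutoff equal to one near $\Sigma$, with $|z|\,|d\chi|$ small. Then $\om+s\,d\lambda$ differs from a convex combination by the small term $s\,d\chi\wedge\lambda'$.
\end{proof}

\begin{lemma}\label{lem:pack}
{\rm(Packing the ruled piece)} Let $\Sigma$ have positive genus, and let $d\in\Z$, $m\ge1$ and $A,f>0$. Let $\eps_1,\dots,\eps_n\in(0,f)$ satisfy $2fA+df^2>\sum\eps_j^2$. Then there is a symplectic manifold $R$, fibered over $\Sigma$ by symplectic spheres of area $f$, with a symplectic section $\sigma$ of area $A$ and square $-d$, such that the complement of $\sigma$ and of some $m$ fibers contains disjoint balls of capacities $\eps_j$.
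\end{lemma}

\begin{proof}
Take any symplectic ruled surface over $\Sigma$ with a symplectic section $\sigma$ of square $-d$. Let $\tilde R$ be its blowup along $n$ small balls disjoint from $\sigma$. The class
\[
a=f\sigma+(A+df)F-\sum\eps_jE_j
\]
takes the values $f,A,\eps_j$ on $F,\sigma,E_j$, and $a^2=2fA+df^2-\sum\eps_j^2>0$. Spheres have degree zero over $\Sigma$, so the only exceptional classes are $E_j$ and $F-E_j$. Hence $a\in\K(\tilde R)$. By Theorem \ref{thm:known}\eqref{k:stab} there is a deformation equivalent form in the class $a$ for which $\sigma$ is symplectic.

Choose a tamed $J$ that is generic among those making $\sigma$ holomorphic. No sphere lies in $\sigma$, so all simple spheres are regular. By McDuff \cite{mcd90}, the classes $E_j$ are represented by embedded $J$-spheres, and there are embedded $J$-spheres in class $F$ through $m$ generic points. By positivity of intersections the former are disjoint from each other, from the latter, and from $\sigma$. Blowing them down gives a minimal ruled surface $R$ with the required balls.

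Finally, choose a tamed structure on $R$ that agrees with $J$ near $\sigma$ and the $m$ spheres. Its spheres in class $F$ are the fibers of a smooth fibration \cite{mcd90}, and each meets $\sigma$ once, transversally.
\end{proof}

\subsection{The sum}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
\emph{Step 1: Standard neighborhoods.} Choose $\pi:N\to\Sigma$ with positively symplectic fibers, so that $N$ misses $L$ and the double points of $C$, and $C\cap N$ is a union of fibers. This is possible because the positive symplectic complements of $T\Sigma$ form a set that is star-shaped about the symplectic orthogonal. Lemma \ref{lem:std} gives a deformation in the sense of Definition \ref{def:rel}. After it, and after shrinking $N$, we may assume that $\om$ is standard on $N=\{\rho<\eta\}$.

Put $A=\om(\Sigma)$ and $d=\Sigma\cdot\Sigma$. The hypothesis $a^2>[\om]^2$ is exactly the inequality in Lemma \ref{lem:pack}. Let $R$ be given by that lemma, with $m\ge\#(C\cap\Sigma)$. Identify $\sigma$ with $\Sigma$ by an area-preserving map under which the points of $C\cap\Sigma$ lie on fibers missing the balls. The normal bundle of $\sigma$ is dual to that of $\Sigma$. Apply Lemma \ref{lem:std} to $\sigma$ and the fibers of $R$, away from the balls. A punctured neighborhood of $\sigma$ then becomes $P\times(-\eta',0)$, with the form $\pi^*\om_\Sigma+d(\rho\alpha)$, where now $\rho<0$.

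\emph{Step 2: Gluing.} Glue $R\setminus\sigma$ to $P\times(-\eta',\eta)$ along this punctured neighborhood. The result $N'$ is a symplectic manifold fibered over $\Sigma$ by symplectic disks of area $f+\eta$. By Smale's theorem, the group of diffeomorphisms of a disk fixed near the boundary is contractible. So there is a diffeomorphism $N\to N'$ over $\Sigma$ that is the identity for $\rho\ge\eta/2$.

Pulling back, we obtain a symplectic form $\om'$ on $M$ that equals $\om$ outside $\{\rho<\eta/2\}$ and is positive on the fibers of $\pi$. The set $(N\setminus C,\om')$ contains the balls. The form $\om'-\om$ has compact support in $N$ and fiber integral $f$, so it represents $f$ times the Thom class.

\emph{Step 3: A deformation from $\om$ to $\om'$.} Let $\chi$ be a non-decreasing function with $\chi(\rho)=0$ for $\rho\le\eta/2$ and $\chi(\rho)=\rho$ near $\eta$. Let $\theta$ be the closed form equal to $\om_\chi$ on $N$ and to $\om$ elsewhere. For $u\in[0,1]$ and $K\ge0$ set
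\[
\om_u=(1-u)\om+u\om',\qquad \om_{u,K}=\frac{\om_u+K\theta}{1+K}.
\]
Outside $N$ the form $\om_{u,K}$ is $\om$. For $\rho\ge\eta/2$ it is $\om_\phi$ with $\phi=(\rho+K\chi)/(1+K)$, which is symplectic because $\phi'>0$ and $0<\phi<\eta$. For $\rho\le\eta/2$ we have
\[
(\om_u+K\theta)^2=\om_u^2+2K\,\om_u\wedge\pi^*\om_\Sigma,
\]
and $\om_u\wedge\pi^*\om_\Sigma>0$ since $\om_u$ is positive on the fibers. So $\om_{u,K}$ is symplectic if $u\in\{0,1\}$, and for all $u$ if $K=K_0$ is large. The path
\[
(u,K):\quad(0,0)\to(0,K_0)\to(1,K_0)\to(1,0)
\]
joins $\om$ to $\om'$ through symplectic forms.

Along the path $L$ is Lagrangian and $C$ is a configuration. The relative class is $[\om]+\frac{uf}{1+K}[\Sigma]$. By \eqref{eq:link}, $L$ is $(\delta+\frac{uf}{1+K})$-monotone with unchanged weights. Now apply Proposition \ref{prop:inv} to the path, and Proposition \ref{prop:blow} to the balls.
\end{proof}

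\section{Tori at the transitions}\label{sec:tori}

Until Section \ref{subsec:irr}, $X$ is rational and $t$ is a transition time. A \emph{model} at $t$ consists, for each small $\delta>0$, of a symplectic form on $M=X_{t-\delta}$ in the class $w_{t-\delta}$, and data $(L,C,\Sigma)$ as in Theorem \ref{thm:sum} with $[\Sigma]=c_1(M)$.

\begin{lemma}\label{lem:back}
If $v(t)<v(0)$, then any model at $t$ gives a torus in $(X,\om)$ that is $t$-monotone relative to $C\cup(E_j)_{\eps_j<t}$. Its polynomial $\Wl$, and the restrictions of the $W_{C_i}$ to the critical locus, are those of the model.
\end{lemma}

\begin{proof}
Choose $\delta$ so small that $v(t-\delta)<v(0)$ and no $\eps_j$ lies in $[t-\delta,t)$. Put $f=t-\delta$. By \eqref{eq:wt},
\[
w_{t-\delta}+fc_1(M)-\sum_{\eps_j<t}\eps_jE_j=[\om].
\]
Theorem \ref{thm:sum} gives the torus for some symplectic form in this class, and Theorem \ref{thm:known}\eqref{k:unique} identifies that form with $\om$.
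\end{proof}

In two of the models, $\Sigma$ is obtained from a holomorphic cycle of rational curves by smoothing the nodes in small balls. The result is a symplectic torus.

\subsection{Endings at a del Pezzo surface}

\begin{proposition}\label{prop:dp}
If $c=0$, then $X$ contains a torus whose potential has a critical value of valuation $\tau$. If $Y=\P^2$ and all $\eps_j<\tau$, there are three distinct such values.
\end{proposition}

\begin{proof}
Here $w_{\tau-\delta}=\delta c_1(M)$, and $\tau^2c_1(M)^2\ge[\om]^2>0$. So this is the monotone class on a del Pezzo surface. Vianna \cite{vianna} constructs an almost toric fibration on $M$ with a monotone fiber $L$. After nodal trades at the corners, the preimage of the boundary of the base is a symplectic torus $\Sigma$. The tangent planes to the fibers give a section of the anticanonical bundle that is real along $L$ and vanishes simply along $\Sigma$ \cite[Section 8]{sym}, which implies \eqref{eq:link}. This is a model with $C$ empty.

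The potentials $\Wl$ of these fibers were computed by Pascaleff--Tonkonog \cite{pt}; see also \cite[Table 1]{vw:at}. Each has non-negative coefficients, and its Newton polygon contains the origin in its interior. As in Galkin \cite{galkin}, $\Wl$ is then proper and strictly convex in logarithmic coordinates on the positive real locus. Its minimum is a non-degenerate critical point with positive value, which lifts by Lemma \ref{lem:back}, \eqref{eq:expand} and Hensel's lemma. For $M=\P^2$ we take $\Wl=y_1+y_2+(y_1y_2)^{-1}$, which has three non-degenerate critical points with distinct non-zero values.
\end{proof}

\subsection{Endings at a conic bundle}

\begin{proposition}\label{prop:conic}
If $c>0$, then $X$ contains a torus whose potential has a critical value of valuation $\tau$. If all $\eps_j<\tau$, there are four distinct such values.
\end{proposition}

\begin{proof}
Let $r$ be the number of indices with $\eps_j=\tau$. We have $w_{\tau-\delta}=\delta c_1(M)+cF$. If $r\ge1$, we may replace one exceptional class $E_j$ of $M$ by $F-E_j$. So either $M$ is the $r$-fold blowup of $\P^1\times\P^1$, or $r=0$ and $M$ is the first Hirzebruch surface.

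\emph{Step 1: The model.} In the first case, let $z$ be the coordinate on the base and $w$ the coordinate on the fiber. Blow up distinct points $(z_j,0)$ with $0<|z_j|<1$. Give the factors areas $2\delta+c$ and $2\delta$, bisected by the unit circles. For small $\delta$ we may choose these area forms to be flat on a disk of area $3\delta/2$ about $w=0$, and on disjoint disks of that area about the $z_j$ in $\{|z|<1\}$. The blowup of size $\delta$ is then K\"ahler, and the form is unchanged near $L=\{|z|=|w|=1\}$.

Let $C=(F_+,F_-)$ consist of a general fiber over $\{|z|<1\}$ and one over $\{|z|>1\}$. Evaluating on the four hemispheres and the exceptional curves shows that $L$ is $\delta$-monotone with both weights $c/2$. The polar divisor $D$ of $dz\wedge dw/zw$ on $M$ is a cycle of four spheres, and the same evaluation gives $\beta\cdot D=\mu(\beta)/2$. Let $\Sigma$ be its smoothing.

\emph{Step 2: Disks of degree at most one.} We use the integrable complex structure. A sphere not contained in a fiber meets both $F_+$ and $F_-$, so it does not occur in these degrees. Spheres in fibers have $c_1\ge1$, and those with $c_1=1$ miss $L$. Every non-constant disk meets $D$. So the stable disks in question are smooth and meet $D$ once.

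Those of degree zero are the two hemispheres of a fiber. For a disk meeting $F_\pm$, the function $z$ is an isomorphism onto a hemisphere, and its zero or pole accounts for the intersection with $D$. For $F_-$ this forces $w$ to be constant. For $F_+$ it forces
\[
w=e^{i\vartheta}B_I(z),\qquad B_I(z)=\prod_{j\in I}\frac{z-z_j}{1-\bar z_jz},\qquad I\subset\{1,\dots,r\}.
\]
The functions $(z,w/B_I(z))$ are holomorphic coordinates near this disk and near $L$. In them, $L$ is the product torus and the disk is a coordinate disk. The coordinate change on $L$ is isotopic to a linear one, so the disk is regular and counts with sign $+1$, as in \cite{aak}. Writing $x,y$ for the monomials of the $w$-circle and the $z$-circle, we obtain
\[
\Wl=x+x^{-1},\qquad W_{F_+}=y(1+x)^r,\qquad W_{F_-}=y^{-1}.
\]

For the Hirzebruch surface, take the fiber over the origin in the polygon
\[
|u_1|\le\delta,\qquad u_2\ge-\delta-c/2,\qquad u_1+u_2\le\delta+c/2,
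\]
with $D$ the toric boundary and $C$ as before. The formulas are the same \cite{co}, except that $W_{F_-}=(xy)^{-1}$.

\emph{Step 3: Critical points.} Apply Lemma \ref{lem:back}. The exponent of $y$ in $y^{\partial\beta}$ is $\beta\cdot F_+-\beta\cdot F_-$. The potential in $X$ therefore has the form
\[
q^{-\tau}W=G(x)+q^{c/2}\big(yG_+(x)+y^{-1}G_-(x)\big)+q^cG_2(x,y),
\]
where all four series have coefficients in $\Lam_0$. The critical locus of $\Wl$ is $\{x=\pm1\}$. So modulo $\Lam_{>0}$ we have $G\equiv x+x^{-1}$, $G_+(1)\equiv2^r$ and $G_-(1)\equiv1$. The equations $q^{-\tau}x\partial_xW=q^{-\tau-c/2}y\partial_yW=0$ reduce to
\[
x-x^{-1}\equiv0,\qquad yG_+(x)-y^{-1}G_-(x)\equiv0.
\]
The solutions $(1,\pm2^{-r/2})$ are non-degenerate. They lift to critical points at which $q^{-\tau}W\equiv2$.

If $r=0$, then $G_\pm(-1)$ are units, and there are also two solutions with $x\equiv-1$. Each of the four solutions satisfies $x=x_*+O(q^{c/2})$, where $x_*\equiv\pm1$ is a critical point of $G$. Its critical value is
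\[
q^\tau\big(G(x_*)+2q^{c/2}yG_+(x)+O(q^c)\big).
\]
The two solutions with the same $x_*$ have opposite reductions of $y$, so the four values are distinct.
\end{proof}

\subsection{Contractions}

\begin{proposition}\label{prop:contr}
If $t<\tau$ satisfies \eqref{eq:cond}, then $X$ contains a torus whose potential has a critical value with leading term $-q^t$.
\end{proposition}

\begin{proof}
The polynomial $y_1+y_2+y_1y_2$ has a non-degenerate critical point at $(-1,-1)$, with value $-1$. So it suffices to find a $t$-monotone torus with this $\Wl$. Put $Z=X_t$, and number the classes of area $t$ as $E_1,\dots,E_r$.

\emph{Case 1: $v(t)<v(0)$.} Realize $Y$ as a del Pezzo surface, and $Z$ as its blowup at very general points of an irreducible nodal anticanonical curve. Let $D\subset Z$ be the proper transform of this curve.

Every curve in $Z$ other than $D$ meets $D$. Indeed, a curve disjoint from $D$ gives a linear equivalence on $D$ between a divisor restricted from $Y$ and a combination of the chosen points. For very general points the combination must be zero. This is impossible, as the anticanonical class of $Y$ is ample.

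By \eqref{eq:wt}, $w_t$ is therefore positive on every irreducible curve other than $D$ and the $E_j$. By Lemma \ref{lem:vol} it is positive on these too, and it has positive square. So $w_t$ is ample, by the Nakai criterion for real classes \cite[Theorem 2.3.18]{laz}.

Let $p_1$ be the node of $D$, and let $p_2,\dots,p_r$ be smooth points of $D$. Choose general very ample curves $C_i$, missing these points, whose classes span a cone containing $w_t$ in its interior. Choose a K\"ahler form in the class $w_t$ that is Euclidean in holomorphic coordinates near each $p_i$, with $D=\{z_1z_2=0\}$ near $p_1$. Add $\delta$ times a closed $(1,1)$-form that represents $c_1(Z)$ and vanishes near the $p_i$.

For small $\delta$, Proposition \ref{prop:exc} applies with $\delta$ in place of $t$. The blowup $M$ has class $w_t+\delta c_1(M)=w_{t-\delta}$. The proper transform of $D$ together with $E_1$ is an anticanonical cycle of two spheres, and it meets each coordinate disk of $L_\delta$ once. Its smoothing $\Sigma$ therefore satisfies \eqref{eq:link}. We have a model, and Lemma \ref{lem:back} gives the torus.

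\emph{Case 2: $v(t)\ge v(0)>3t^2$.} We show that the first ball can be doubled, that is, $a=[\om]-tE_1$ lies in $\K(X)$. We have $a^2=[\om]^2-3t^2>0$ and $a\cdot[\om]>0$. It remains to consider exceptional classes $B$ with $m=B\cdot E_1\ge1$. The projection $\bar B$ of $B$ to $H^2(Z)$ has positive area and $\bar B^2\ge m^2-1\ge0$. The reverse Cauchy--Schwarz inequality gives
\[
w_t\cdot B>0,\qquad w_t\cdot B\ge\sqrt{v(t)(m^2-1)},
\]
and hence $w_t\cdot B>t(m-1)$. By \eqref{eq:wt}, $[\om]\cdot B\ge t+w_t\cdot B>tm$, as required. Since $\K(X)$ is open, it also contains $a'=a-\eta E_1$ for some $\eta>0$.

The symplectic blow-down $Z$ has class $[\om_Z]=w_t+tc_1(Z)$. Both $w_t$ and $[\om_Z]$ lie in $\K(Z)$, so they lie in the interior of a cone spanned by finitely many integral classes in $\K(Z)$. These classes pair positively with each other. By Theorem \ref{thm:known}\eqref{k:exist}, suitable multiples of them are realized by a configuration $C$.

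Blow up small balls away from $C$, and apply Theorem \ref{thm:known}\eqref{k:stab} to the class $a'$ and the configuration $C\cup(E_j)_{\eps_j\le t}$. Then blow these $E_j$ down again. We obtain a form on $Z$ in the class $[\om_Z]$, a configuration in the classes $[C_i]$, and disjoint balls in its complement. The first ball has capacity $2t+\eta$ and the others have capacities $\eps_j$. Apply Proposition \ref{prop:exc} to the first $r$ balls and Proposition \ref{prop:blow} to the rest. The resulting form has class $[\om]$, and Theorem \ref{thm:known}\eqref{k:unique} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Combine Propositions \ref{prop:dp}, \ref{prop:conic} and \ref{prop:contr} with Theorem \ref{thm:fooo}.
\end{proof}

\subsection{Irrational ruled surfaces}\label{subsec:irr}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The rational case is Theorem \ref{thm:trans} with $t=\tau$. Suppose that $Y$ fibers over a surface $B$ of positive genus. Choose standard generators of $\pi_1(B)$ whose first pair is represented by simple loops $\gamma,\gamma'$.

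Consider the flat $\P^1$-bundle with holonomy $w\mapsto\pm w$ along $\gamma$, holonomy $w\mapsto1/w$ along $\gamma'$, and trivial holonomy along the other generators. The lifts of the two rotations to $SU(2)$ commute for one sign and anticommute for the other. So both topological types occur, and we may identify $Y$ with such a bundle. The surface $\Sigma_0=\{w=0,\infty\}$ is a connected unramified double cover of $B$, of square zero. Write
\[
[\om]=\tau[\Sigma_0]+cF-\sum\eps_jE_j.
\]
Since $[\om]^2=4\tau c-\sum\eps_j^2$, we have $c>0$.

Give $Y$ the locally product form with round fibers of area $2\delta$ and base of area $c$. The equators over $\gamma$ form a Lagrangian torus $L$. For each $j$ with $\eps_j=\tau$, blow up a ball of capacity $\delta$ centered on $\Sigma_0$, in a product of disks of area $3\delta/2$. For small $\delta$ these charts may be taken over disjoint disks in $B\setminus\gamma$. Let $M$ be the blowup and $\Sigma$ the proper transform of $\Sigma_0$. The symplectic class of $M$ is $\delta[\Sigma]+cF$.

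The classes of disks on $L$ are generated by a hemisphere, $F$ and the exceptional curves. On these generators $\om(\beta)/\delta=\mu(\beta)/2=\beta\cdot\Sigma$. So $L$ is $\delta$-monotone with $C$ empty, and \eqref{eq:link} holds.

Choose a compatible structure on $Y$ that preserves the horizontal and vertical subspaces, makes the projection to $B$ holomorphic, and is Euclidean in the charts. Lift it to $M$. Since $\pi_2(B,\gamma)=0$, every stable disk lies in a fiber over $\gamma$. Those of index two are the hemispheres, which are regular. Hence $\Wl=x+x^{-1}$.

Apply Theorem \ref{thm:sum} with $f=\tau-\delta$ and the capacities $\eps_j<\tau$. The resulting class is $[\om]$, and the hypotheses hold for small $\delta$ because the volume of $M$ tends to zero. By Theorem \ref{thm:known}\eqref{k:unique} we obtain a torus in $(X,\om)$ with $q^{-\tau}W\equiv x+x^{-1}$. As $\gamma$ has infinite order in $\pi_1(X)$, the boundary of every disk is a multiple of the equator. So $W$ depends on $x$ alone, and it has a critical point by Hensel's lemma. Theorem \ref{thm:fooo} finishes the proof.
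\end{proof}

\section{Split-generation}\label{sec:gen}

We use the following results of Abouzaid--Fukaya--Oh--Ohta--Ono \cite[Theorems 1.7, 1.8, 1.10, 1.13, 1.14]{afooo}. Let $\mathbf L$ be a finite collection of cleanly intersecting Lagrangian branes with weakly bounding cochains. The closed-open map from $QH(X)$ to the Hochschild cohomology of $\mathbf L$ is a unital ring homomorphism, dual to the open-closed map. If it is injective, then it is an isomorphism and $\mathbf L$ split-generates the Fukaya category.

Its components of length zero are unital ring homomorphisms $\CO_L:QH(X)\to HF(L,b)$. For the tori above we have the identity of Auroux, Kontsevich and Seidel,
\begin{equation}\label{eq:aks}
\CO_L(c_1)=W(b)\cdot1;
\end{equation}
see \cite[Section 6]{auroux}. A Lagrangian sphere $S$ bounds no non-constant disk of index less than two for generic $J$. So it is weakly unobstructed with $b=0$, and $HF(S)\cong H(S,\Lam)$ by parity. Moreover
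\begin{equation}\label{eq:sphere}
\int_S\CO_S(a)=\langle a,[S]\rangle,\qquad a\in QH(X),
\end{equation}
where $\langle\ ,\ \rangle$ is the Poincar\'e pairing. Indeed, for degree reasons a correction would count stable disks of index two through a generic point of $X$, and there are none.

The next proposition shows that the maps $\CO_L$ of finitely many tori and spheres are jointly injective. After Hamiltonian perturbations that make these Lagrangians transverse, it implies Corollary \ref{cor:gen}. Semisimplicity for generic parameters is due to Bayer \cite{bayer}, and the cubic relation for a Lagrangian sphere is studied by Biran--Membrez \cite{bm}.

\begin{proposition}\label{prop:gen}
Under the hypotheses of Corollary \ref{cor:gen}, the ring $QH(X)$ is a product of copies of $\Lam$. For each primitive idempotent $e$ there is a Lagrangian torus or sphere $L$ with $\CO_L(e)\ne0$.
\end{proposition}

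\begin{proof}
The ring $QH(X)$ is commutative, of dimension $k+3$ if $Y=\P^2$ and $k+4$ otherwise. We exhibit this number of characters $\chi:QH(X)\to\Lam$, sorted by the valuation of $\chi(c_1)$.

Consider a torus with a critical point $b$. Since $\CO_L$ is unital, $\CO_L(e)\ne0$ for some primitive idempotent $e$. By \eqref{eq:aks} the corresponding character has $\chi(c_1)=W(b)$. Propositions \ref{prop:dp} and \ref{prop:conic} thus give three or four characters of valuation $\tau$. Proposition \ref{prop:contr} gives one of valuation $t$ for each simple transition $t$.

Now let $E_1,\dots,E_r$, $r\ge2$, be the classes contracted at a time $t<\tau$. By Theorem \ref{thm:known}\eqref{k:sphere}, the differences $E_i-E_j$ are classes of Lagrangian spheres. Their Dehn twists act on $QH(X)$ by ring automorphisms that permute the $E_i$. The class $s=E_1-E_2$ spans the $(-1)$-eigenspace of a transposition. Hence
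\[
c_1*s=\lambda s,\qquad s*s*s=\kappa s
\]
for some $\lambda,\kappa\in\Lam$.

For a class $A$ with $c_1(A)\in\{1,2\}$, let $N_A$ count spheres in class $A$ through $c_1(A)-1$ generic points. We have $N_{E_j}=1$. Any other class with $N_A\ne0$ is that of an irreducible curve for generic $J$, so it pairs non-negatively with $F$ and all the $E_j$. By \eqref{eq:normal} it satisfies $\om(A)\ge\tau c_1(A)$. The divisor axiom gives
\begin{gather*}
-2\lambda=\langle c_1*s,s\rangle=\sum_{c_1(A)=1}N_A(A\cdot s)^2q^{\om(A)}=2q^t+O(q^\tau),\\
s*s=-2[\mathrm{pt}]+\big(q^t(E_1+E_2)+O(q^\tau)\big)+O(q^{2\tau})\cdot1,
\end{gather*}
where the middle term lies in $H^2(X,\Lam)$. So $\lambda$ has valuation $t$, and $-2\kappa=\langle s*s,s*s\rangle$ has leading term $-2q^{2t}$.

In particular $s$ is not nilpotent. Some character therefore has $\chi(s)\ne0$, and then $\chi(c_1)=\lambda$. The tuple $(\chi(E_1),\dots,\chi(E_r))$ is not constant, so it has at least $r$ distinct permutations. This gives $r$ characters of valuation $t$, each non-zero on some $E_i-E_j$.

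The number of distinct characters found is at least $\dim QH(X)$. So the ring is semisimple and there are no other characters. Finally, suppose that the idempotent $e$ belongs to a character with $\chi([S])\ne0$ for a Lagrangian sphere $S$. By \eqref{eq:sphere},
\[
\int_S\CO_S(e)=\langle e*[S],1\rangle=\chi([S])\,\langle e,1\rangle,
\]
which is non-zero because the Poincar\'e pairing is non-degenerate.
\end{proof}

\end{document}
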